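\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\newenvironment{stmt}[1]{\par\medskip\noindent{\bf #1.}\ \itshape}{\par\medskip}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\bR}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\var}{\varepsilon}
\newcommand{\capa}{\operatorname{cap}}

\title{\bf K\"ahler potentials and the isoperimetric inequality for the complex
Monge--Amp\`ere operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using convexity in the space of K\"ahler potentials, we prove that among compact subsets of
$\bC^n$ of given transfinite diameter, complex ellipsoids have the greatest volume. From this
we derive a symmetrization principle for plurisubharmonic functions that assumes no symmetry.
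It yields Talenti's comparison theorem for the complex Monge--Amp\`ere equation, hence the
optimal form of Ko\l odziej's uniform estimate, and the sharp isocapacitary, Brezis--Merle,
and Moser--Trudinger inequalities. Berman and Berndtsson had obtained results of this kind for
circle invariant functions. On the complement of a suitable divisor in a Fano manifold, the
isoperimetric inequality holds precisely when the divisor is K--semistable.
\end{abstract}

\section{Introduction}

On a compact K\"ahler manifold $(X,\omega)$ of dimension $n$, the smooth functions $\varphi$
with $\omega_\varphi=\omega+dd^c\varphi>0$ form the space $\cH$ of K\"ahler potentials. We use
$d^c=i(\bar\partial-\partial)/4\pi$, so that $(dd^c\log|z|^2)^n$ is a unit mass in $\bC^n$.
Mabuchi and Semmes \cite{Ma,S} gave $\cH$ a connection, whose geodesics have become a basic
tool of K\"ahler geometry; \cite{Da} is a recent survey. Lempert \cite{L1} found that this
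geometry is governed by rearrangements. A convex Lagrangian on $T\cH$ is parallel exactly when
its value on $\xi\in T_\varphi\cH$ depends only on the distribution of $\xi$ with respect to
$\omega_\varphi^n$, and under mild regularity assumptions geodesics minimize the action of all
such Lagrangians. He suggested that this point of view should have applications in analysis.

In classical analysis the main use of rearrangements is symmetrization. The isoperimetric
inequality, applied to level sets, reduces one extremal problem after another to radial
functions. This is how one proves the theorems of P\'olya--Szeg\H o, Faber--Krahn, and Moser
\cite{Mo}, and Talenti's comparison theorem for the Laplacian \cite{T1}. For the real
Monge--Amp\`ere operator Talenti and Tso \cite{T2,Ts} built a parallel theory, in which level
sets are measured by their mean width.

The complex Monge--Amp\`ere operator has had no such theory. Its fundamental estimate,
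Ko\l odziej's \cite{K}, comes from comparing volume with capacity and iterating. Following
Demailly \cite{De}, \AA hag, Cegrell, Ko\l odziej, Ph\d am, and Zeriahi \cite{ACKPZ} determined
the right exponent in that comparison, at the cost of a polynomial factor. Inequalities of
Moser--Trudinger type are in \cite{BB2,DGL,WWZ}. The work closest to ours is by Berman and
Berndtsson. They proved that Schwarz symmetrization does not increase the energy of
{\sl circle invariant} plurisubharmonic functions in the ball, and deduced sharp inequalities
for such functions \cite{BB1,BB2}. For general functions they came arbitrarily close to the
critical exponents, and left the sharp inequalities open. They also showed that their
symmetrization theorem fails in balanced domains other than ellipsoids.

We will show that the geometry of $\cH$ produces a complete theory of symmetrization, provided
level sets are measured by their transfinite diameter. Recall its definition. If
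$e_1,\dots,e_N$ are the monomials on $\bC^n$ of degree $\le k$, and $l_k$ is the sum of their
degrees, then for compact $K\subset\bC^n$
\[
d(K)=\lim_{k\to\infty}\ \max_{z_1,\dots,z_N\in K}\big|\det\big(e_i(z_j)\big)\big|^{1/l_k},
\]
see \cite{Z}. Write $B_r$ for the ball of radius $r$ about $0$, and let
$r(K)=d(K)/d(\overline B_1)$, the radius of a ball with the same transfinite diameter as $K$.
For a bounded open $\Omega$ let $r(\Omega)$ be the supremum of $r(K)$ over compact
$K\subset\Omega$. We denote Lebesgue measure by $|\ |$. An ellipsoid will mean the image of
$\overline B_1$ under a complex affine automorphism of $\bC^n$.

\begin{stmt}{Theorem 1.1 (=Theorems 3.1, 4.1, Isoperimetric inequality)}
Every compact $K\subset\bC^n$ satisfies $|K|\le|B_{r(K)}|$. If $K$ is not pluripolar, equality
holds if and only if $K$ is the union of an ellipsoid and a pluripolar set.
\end{stmt}

For $n=1$ the inequality is P\'olya's \cite{P}. In higher dimensions there were bounds of volume
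by other capacities, see \cite{BJZ}, but to our knowledge none that identifies extremal sets.

Now let $\Omega\subset\bC^n$ be a bounded domain, $B=B_{r(\Omega)}$, and let $\cP_0(\Omega)$
consist of the bounded plurisubharmonic functions on $\Omega$ that tend to $0$ at
$\partial\Omega$. We rearrange $u\in\cP_0(\Omega)$ in the manner of \cite{L1}, each function
being distributed according to its own Monge--Amp\`ere measure.

\begin{stmt}{Theorem 1.2 (=Theorem 6.1, Principle of symmetrization)}
For $u\in\cP_0(\Omega)$ there is a unique radial $u^\#\in\cP_0(B)$ such that
\[
\int_{u<t}(dd^cu)^n=\int_{u^\#<t}(dd^cu^\#)^n\qquad\text{for all }t\in\bR.
\]
It satisfies $\inf u^\#=\inf u$, and $|\{u<t\}|\le|\{u^\#<t\}|$ for all $t\in\bR$.
\end{stmt}

Thus symmetrization preserves all energies $\int\chi(u)(dd^cu)^n$, and can only increase
$\int\Phi(-u)$ when $\Phi\ge0$ is increasing. Transfinite diameter is the right measure of
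$\Omega$ here: for smooth, strongly pseudoconvex, balanced $\Omega$, no ball smaller than $B$
would do (Example 8.3).

\begin{stmt}{Theorem 1.3 (=Theorem 6.2, Comparison theorem)}
Suppose $u\in\cP_0(\Omega)$, and $(dd^cu)^n$ has a density $\le f\in L^1(\Omega)$. Let $v$ be
the radial plurisubharmonic function on $B$, zero on $\partial B$, whose Monge--Amp\`ere
density is the radially decreasing rearrangement of $f$. Then $|\{u<t\}|\le|\{v<t\}|$ for all
$t$, and $\sup|u|\le\sup|v|$.
\end{stmt}

This contains Ko\l odziej's a priori estimate, and gives the best possible bound for $\sup|u|$
in terms of $r(\Omega)$ and the distribution of $f$. Theorem 1.2 also settles the sharp
inequalities mentioned above (Theorem 7.1). For example, with
$e(u)=\int_\Omega(-u)(dd^cu)^n$,
\[
\log\frac1{|B|}\int_\Omega e^{-u}\le\frac{e(u)}{(n+1)^{n+1}}+1+\frac12+\dots+\frac1n ,
\]
and among compact subsets of a ball with given volume, concentric balls have the least
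Monge--Amp\`ere capacity.

Entire plurisubharmonic functions $u=\log^+|z|^2+O(1)$ represent the bounded potentials on
projective space $\bP_n$. For them the principle can be expressed through the least action
$\cL_T$ of \cite{L1}. Let $u^\flat$ be the largest plurisubharmonic minorant of the Schwarz
symmetrization of $u$.

\begin{stmt}{Theorem 1.4 (=Theorem 8.1)}
If $u,v$ are bounded potentials on $\bP_n$ and $v$ is radial, then
$\cL_T(v,u^\flat)\le\cL_T(v,u)$ for every strongly continuous, invariant, convex Lagrangian
that is decreasing.
\end{stmt}

Theorem 1.1 is true because the hyperplane at infinity is K\"ahler--Einstein. To make this
precise, let $D\subset X$ be a smooth ample divisor with $c_1(X)=(1+a)c_1(\cO(D))$, $a>0$.
Then $X\setminus D$ carries a Ricci flat volume form $\nu$, and its compact subsets have an
invariant $\sigma(K)$ that generalizes $\log r(K)^2$; see section 2.

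\begin{stmt}{Theorem 1.5 (see Theorem 3.1)}
Let $n\ge2$. There is a constant $C$ such that $\nu(K)\le Ce^{a\sigma(K)}$ for all compact
$K\subset X\setminus D$ if and only if the Fano manifold $D$ is K--semistable. For the best
constant, $-\log C$ is the infimum of the Ding functional of $D$.
\end{stmt}

Our tools are Berndtsson's convexity theorem \cite{Be} and the formulas of Rumely and
Berman--Boucksom that connect transfinite diameter with Monge--Amp\`ere energy \cite{R,BBo}. If
$u$ is the extremal function of $K$, we follow the path of potentials $s\mapsto\max(u,s)$. For a
ball this is the nondifferentiable geodesic of \cite[Example 5.4]{L1}. Its initial velocity is
a characteristic function, and so a volume occurs in the initial slope of Berndtsson's convex
function. We compare this slope with the behavior as $s\to\infty$. Such a comparison with
infinity is the idea of Berndtsson--Lempert's proof of the Ohsawa--Takegoshi theorem \cite{BL}.
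The link between balanced domains and K\"ahler--Einstein metrics on $\bP_{n-1}$ is in
\cite{BB1}, and the Ding functional was a source of sharp inequalities in \cite{F}. The second
ingredient is an inequality of Gr\"otzsch type for transfinite diameter, Lemma 5.2. With these
two in hand we can argue on level sets as Talenti did.

We do not know whether there is an equally exact theory for Fubini--Study volume on $\bP_n$.

Contents. Section 2 fixes the setting and states the results we quote. The isoperimetric
inequality is proved in section 3, and its extremal sets are found in section 4. Section 5
estimates how fast sublevel sets grow. Theorems 1.2 and 1.3 follow in section 6, the sharp
inequalities in section 7. Section 8 relates symmetrization to action.

\section{Potentials and divisors}

Let $X$ be a connected compact complex manifold of dimension $n$, and $D\subset X$ a smooth
ample divisor with $c_1(X)=(1+a)c_1(\cO(D))$, $a>0$. Put $Y=X\setminus D$. Choose a positively
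curved metric on $\cO(D)$, and let $e^{-g}$ be the squared length of the canonical section. Then
\[
dd^cg=\omega-[D]
\]
with a K\"ahler form $\omega$. Let $V=\int_X\omega^n=\int_D\omega^{n-1}$. The Ricci form of a
volume form with local density $e^{-\phi}$ is $dd^c\phi$. We fix a smooth volume form $\nu_X$ on
$X$ with Ricci form $(1+a)\omega$, and let $\nu=e^{(1+a)g}\nu_X$ on $Y$.

In the {\sl standard case} $X=\bP_n$, $Y=\bC^n$, $g=\log(1+|z|^2)$, $a=n$, $V=1$, and $\nu$ is
Lebesgue measure. Theorems 1.1--1.4 need this case only.

Write $\cP(X),\cP(D)$ for the bounded $\omega$--plurisubharmonic functions on $X$ and $D$. If
$\varphi\in\cP(X)$, then $u=g+\varphi$ is plurisubharmonic on $Y$, and
$(dd^cu)^n=\omega_\varphi^n$. The Monge--Amp\`ere energies are
\[
E(\varphi)=\frac1{(n+1)V}\sum_{j=0}^n\int_X\varphi\,\omega_\varphi^j\wedge\omega^{n-j},\qquad
E_D(\psi)=\frac1{nV}\sum_{j=0}^{n-1}\int_D\psi\,\omega_\psi^j\wedge\omega^{n-1-j}.
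\]
We abbreviate $E_D(\varphi|D)$ to $E_D(\varphi)$. Both energies are increasing, commute with the
addition of constants, and are continuous along uniformly bounded decreasing sequences. Also
\[
E(\varphi')-E(\varphi)\ge\frac1V\int_X(\varphi'-\varphi)\,\omega_{\varphi'}^n,\qquad
\varphi,\varphi'\in\cP(X). \tag{2.1}
\]
For these facts, and for pluripotential theory in general, we refer to \cite{BT,GZ}. The
restriction formula of \cite[section 4]{BBo} says that for $\varphi\in\cP(X)$
\[
(n+1)E(\varphi)=nE_D(\varphi)+\frac1V\int_Y(g+\varphi)\,\omega_\varphi^n
-\frac1V\int_Yg\,\omega^n. \tag{2.2}
\]
(It amounts to integrating $\int g(\omega_\varphi^n-\omega^n)$ by parts.)

Let $F\subset Y$ be compact and not pluripolar, and $h:F\to\bR$ bounded and lower
semicontinuous. Denote by $\varphi_{F,h}$ the upper semicontinuous regularization, on $X$, of
the supremum of all $\omega$--plurisubharmonic $\varphi$ with $g+\varphi\le h$ on $F$. It is
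standard that $\varphi_{F,h}\in\cP(X)$, and
\[
\begin{gathered}
g+\varphi_{F,h}\le h\ \text{ on $F$, apart from a pluripolar set;}\\
\omega_{\varphi_{F,h}}^n\ \text{ is carried by }\{x\in F:g(x)+\varphi_{F,h}(x)=h(x)\}.
\end{gathered}\tag{2.3}
\]
The second property comes from balayage on the open set where $g+\varphi_{F,h}<h$, and on
$X\setminus F$. Since $-g$ is $\omega$--plurisubharmonic, $g+\varphi_{F,h}\ge\inf h$ on $Y$.

We put $\varphi_F=\varphi_{F,0}$ and define
\[
\sigma(F)=-E_D(\varphi_F).
\]
For pluripolar $F$ let $\sigma(F)=-\infty$. This is an increasing set function. We extend it to
open sets by taking the supremum over compact subsets; it is finite on nonempty open
$\Omega\Subset Y$. By (2.2) and (2.3), nonpluripolar compact sets $K,F$ satisfy
\[
n\big(\sigma(F)-\sigma(K)\big)=(n+1)\big(E(\varphi_K)-E(\varphi_F)\big). \tag{2.4}
\]
In the standard case $g+\varphi_K$ is twice the Siciak--Zaharjuta extremal function, and
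Rumely's formula \cite{R}, in the form given in \cite{BBo}, states that
\[
\sigma(K)=\log r(K)^2. \tag{2.5}
\]

Next we recall Berndtsson's theorem \cite[Theorems 1.1, 1.2]{Be}. A path $\varphi_t$ of
$\omega$--plurisubharmonic functions, $t$ in an open interval, is a subgeodesic if
$(s,x)\mapsto\varphi_{\operatorname{Re}s}(x)$ is plurisubharmonic with respect to the pullback
of $\omega$.

\begin{stmt}{Theorem 2.1}
If $\varphi_t$ is a subgeodesic on $X$, bounded locally uniformly in $t$, then
\[
t\mapsto-\log\int_Xe^{-(1+a)\varphi_t}\,d\nu_X
\]
is convex. If it is affine, then any two of the currents $\omega_{\varphi_t}$ are pullbacks of
one another by automorphisms of $X$.
\end{stmt}

Finally we need that the Fubini--Study metric minimizes the Ding functional, and that the
minimizer is unique up to automorphisms. This is due to Ding--Tian and Bando--Mabuchi
\cite{DT,BM}. For bounded potentials it is proved in \cite{Be}, by applying Theorem 2.1 to
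geodesics.

\begin{stmt}{Theorem 2.2}
In the standard case, every $\psi\in\cP(D)$, $D=\bP_{n-1}$, satisfies
\[
\int_De^{-n\psi}\,\omega^{n-1}\le e^{-nE_D(\psi)}.
\]
Equality holds if and only if $\psi=\log(|Az|^2/|z|^2)$ with some $A\in\mathrm{GL}_n(\bC)$.
\end{stmt}

\section{The isoperimetric inequality}

The measure $\nu$ induces a volume form on $D$, as follows. Take local coordinates
$(x,\zeta)\in\bC^{n-1}\times\bC$ in which $D=\{\zeta=0\}$, and write $dx,d\zeta$ for Lebesgue
measures. Then
\[
g=\phi-\log|\zeta|^2,\qquad d\nu=e^H|\zeta|^{-2-2a}\,dx\,d\zeta, \tag{3.1}
\]
where $dd^c\phi=\omega$ and $H$ is pluriharmonic. We set $d\nu_D=(\pi/a)e^{H-a\phi}dx$ on $D$.
If $\zeta$ is multiplied by a nonvanishing holomorphic function $c$, then along $D$ both $H$ and
$a\phi$ increase by $a\log|c|^2$. Hence $\nu_D$ is globally defined. Its Ricci form is
$a\omega|D$. Let
\[
C_D=\sup_{\psi\in\cP(D)}e^{aE_D(\psi)}\int_De^{-a\psi}\,d\nu_D\in(0,\infty]. \tag{3.2}
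\]
Thus $-\log C_D$ is the infimum of the Ding functional of $D$. When $n\ge2$, by Li's theorem
\cite{Li} this infimum is finite if and only if $D$ is K--semistable. Therefore the following
implies Theorem 1.5.

\begin{stmt}{Theorem 3.1}
The supremum of $e^{-a\sigma(K)}\nu(K)$ over nonpluripolar compact $K\subset Y$ equals $C_D$. In
the standard case $C_D=|B_1|$, and $|K|\le|B_{r(K)}|$ for all compact $K\subset\bC^n$.
\end{stmt}

The proof depends on a lemma, that for $n=1$ is a form of the area theorem.

\begin{stmt}{Lemma 3.2}
Given $\varphi\in\cP(X)$, let $u=g+\varphi$ and
\[
J(s)=\frac{e^s}{1+a}\int_Ye^{-(1+a)\max(u,s)}\,d\nu,\qquad s\in\bR.
\]
Then $J$ is increasing, and
\[
e^{-as}\nu(u\le s)\le J(s)\le\lim_{t\to\infty}J(t)=\int_De^{-a\varphi}\,d\nu_D. \tag{3.3}
\]
\end{stmt}

\begin{proof}
We begin with the limit. A compact subset of $Y$ contributes $O(e^{-as})$ to $J(s)$. Using a
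partition of unity, it therefore suffices to compute the limit with a continuous factor $\chi$
inserted in the integral, compactly supported in a coordinate patch as in (3.1). On this patch
$\Phi=\phi+\varphi$ is plurisubharmonic, and we can assume it is bounded. Substitute
$\zeta=\var\eta$, where $\var=e^{-s/2}$. The quantity in question becomes
\[
\frac1{1+a}\iint(\chi e^H)(x,\var\eta)\,
\exp\Big(-(1+a)\max\big(\Phi(x,\var\eta),\log|\eta|^2\big)\Big)\,d\eta\,dx. \tag{3.4}
\]
The integrand is $O\big((1+|\eta|^2)^{-1-a}\big)$, uniformly in $\var$ and $x$. For fixed $x$
the function $\Phi(x,\cdot)$ is subharmonic. Its mean over a small disc about $0$ is
$\ge\Phi(x,0)$, while its supremum there tends to $\Phi(x,0)$ as the disc shrinks. Hence
\[
\Phi(x,\var\eta)\to\Phi(x,0)\quad\text{in }L^1_{\rm loc}(d\eta),\qquad\var\to0. \tag{3.5}
\]
For $c\in\bR$ we have
$\int_\bC\exp\big(-(1+a)\max(c,\log|\eta|^2)\big)d\eta=\pi e^{-ac}(1+a)/a$. By dominated
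convergence (3.4) tends to
\[
\frac\pi a\int\big(\chi e^{H-a\Phi}\big)(x,0)\,dx=\int_D\chi e^{-a\varphi}\,d\nu_D,
\]
and the formula for the limit follows.

Next, $\varphi_s=\max(\varphi,s-g)$ is the maximum of two subgeodesics, so it is a subgeodesic.
It is bounded locally uniformly in $s$, and
\[
(1+a)J(s)=e^s\int_Xe^{-(1+a)\varphi_s}\,d\nu_X. \tag{3.6}
\]
By Theorem 2.1, $-\log J$ is convex. As it has a finite limit at $+\infty$, it must be
decreasing. This shows that $J$ increases, and gives the second inequality in (3.3).

The right derivative of $\max(u,s)$ in $s$ is the characteristic function of $\{u\le s\}$. Since
the sublevel sets of $u$ are relatively compact in $Y$, we can differentiate under the integral
sign. The right derivative of $J$ is $J(s)-e^{-as}\nu(u\le s)$. It is nonnegative, which is the
first inequality in (3.3).
\end{proof}

For later use we note that by Fubini's theorem
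\[
J(s)=\int_s^\infty e^{-at}\nu(u\le t)\,e^{s-t}\,dt. \tag{3.7}
\]

\begin{proof}[Proof of Theorem 3.1]
Apply the lemma to $\varphi=\varphi_K$. By (2.3) $u\le0$ almost everywhere on $K$, whence
\[
\nu(K)\le\nu(u\le0)\le J(0)\le\int_De^{-a\varphi_K}\,d\nu_D\le C_De^{a\sigma(K)}. \tag{3.8}
\]

Conversely, suppose $\nu(K)\le Ce^{a\sigma(K)}$ for all $K$, with a finite $C$. We must show
$C_D\le C$. By regularization, in (3.2) it is enough to consider smooth $\psi$ with
$\omega_\psi>0$ on $D$. Extend such a $\psi$ to a smooth function $\tilde\psi$ on $X$. If $b$ is
large, $\tilde\psi+be^{-g}$ is $\omega$--plurisubharmonic on a neighborhood $N$ of $D$. If $c$
is large, $c-g>\tilde\psi+be^{-g}$ near $\partial N$. Then
\[
\varphi=\begin{cases}\max(\tilde\psi+be^{-g},\,c-g)&\text{on }N\\
c-g&\text{on }X\setminus N\end{cases}
\]
is a continuous element of $\cP(X)$ that extends $\psi$. The sets $K_t=\{g+\varphi\le t\}$ are
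compact. Unless $K_t$ is pluripolar, $\varphi-t\le\varphi_{K_t}$, so that
$\sigma(K_t)\le t-E_D(\psi)$. In all cases
\[
e^{-at}\nu(K_t)\le Ce^{-aE_D(\psi)}.
\]
By (3.7) the same bound holds for $J$, and by (3.3) for $\int_De^{-a\psi}d\nu_D$. Thus
$C_D\le C$.

In the standard case $\nu_D$ is unitarily invariant, hence a multiple of $\omega^{n-1}$. If
$u=\log^+|z|^2$, then $\varphi|D=0$, and (3.7) gives $J(s)=|B_1|$ for $s\ge0$. Therefore
$\nu_D=|B_1|\,\omega^{n-1}$, and $C_D=|B_1|$ by Theorem 2.2. In view of (2.5), inequality (3.8)
says $|K|\le|B_1|\,r(K)^{2n}$. For pluripolar $K$ there is nothing to prove.
\end{proof}

By inner regularity, $\nu(\Omega)\le C_De^{a\sigma(\Omega)}$ also holds for nonempty open
$\Omega\Subset Y$.

\section{Extremal sets}

In this section we are in the standard case.

\begin{stmt}{Theorem 4.1}
A nonpluripolar compact $K\subset\bC^n$ satisfies $|K|=|B_{r(K)}|$ if and only if it is the
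union of an ellipsoid and a pluripolar set.
\end{stmt}

\begin{proof}
Let $\varphi=\varphi_K$ and $u=g+\varphi\ge0$. If $K$ is the union of $\{|Az+b|\le1\}$ and a
pluripolar set, then $u=\log^+|Az+b|^2$. By (3.7) $J=|K|$ on $[0,\infty)$, and by Theorem 2.2
the last inequality in (3.8) is an equality, too. So $|K|=|B_{r(K)}|$.

Suppose now that equality holds throughout (3.8). We pass to homogeneous coordinates
$Z=(\zeta,z)\in\bC\times\bC^n$ and to the plurisubharmonic functions
\[
U(Z)=\varphi([Z])+\log|Z|^2,\qquad U_s=\max(U,\,s+\log|\zeta|^2).
\]
Thus $U(1,z)=u(z)$, $U_0=U$, and $U_s$ corresponds to $\varphi_s=\max(\varphi,s-g)$. Equality
in the last step of (3.8) gives, by Theorem 2.2,
\[
U(0,z)=\log|Az|^2,\qquad A\in\mathrm{GL}_n(\bC).
\]
Equality in the preceding step means that $J$ is constant on $[0,\infty)$. By (3.6) and Theorem
2.1, the currents $\omega_{\varphi_s}$, $s>0$, differ by automorphisms of $\bP_n$. So for
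$s,s'>0$ there is a $G\in\mathrm{GL}_{n+1}(\bC)$ such that $U_s-U_{s'}\circ G$ descends to a
pluriharmonic function on $\bP_n$. This function is constant, and upon scaling $G$ it is $0$.

For $k=1,2,\dots$ let
\[
W_k(\zeta,z)=U_k(e^{-k/2}\zeta,z)=\max\big(U(e^{-k/2}\zeta,z),\,\log|\zeta|^2\big).
\]
By what we have just seen, $U_{1/k}=W_k\circ G_k$ with some $G_k\in\mathrm{GL}_{n+1}(\bC)$. Both
$U_{1/k}$ and $W_k$ are $\log|Z|^2+O(1)$, uniformly in $k$. It follows that $G_k$ and $G_k^{-1}$
are bounded, and a subsequence of $G_k$ tends to an invertible $G$. Now $U_{1/k}\to U$ uniformly
and, as in (3.5),
\[
W_k\to W=\log\max(|Az|^2,|\zeta|^2)\qquad\text{in }L^1_{\rm loc}.
\]
Hence $U=W\circ G$ almost everywhere, and then everywhere, both sides being plurisubharmonic.
In other words, with independent linear forms $l_0,\dots,l_n$ on $\bC^{n+1}$,
\[
u(z)=\log\max\Big(|l_0(1,z)|^2,\ \sum_{j=1}^n|l_j(1,z)|^2\Big).
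\]

Since $|K|>0$, $u$ vanishes on a set of positive measure. One of the two polynomials under the
maximum is therefore identically $1$. If it is the second, then $l_1,\dots,l_n$ are all
multiples of $\zeta$; so $n=1$, and we can interchange $l_0$ and $l_1$. We may thus assume it is
the first. Then $l_0$ is a multiple of $\zeta$, and $Q=\{u=0\}$ is an ellipsoid. By (2.3)
$K\setminus Q$ is pluripolar. Equality in the first step of (3.8) shows that the closed set
$K\cap Q$ has full measure in $Q$, so it is all of $Q$.
\end{proof}

\section{Growth of sublevel sets}

We return to a general pair $(X,D)$. The following estimate takes the place of the coarea
formula in classical symmetrization.

\begin{stmt}{Theorem 5.1}
Let $u$ be a locally bounded plurisubharmonic function on an open $U\subset Y$, and
\[
\Omega_t=\{u<t\},\qquad M(t)=\int_{\Omega_t}(dd^cu)^n.
\]
If $s<t$, $\Omega_s\neq\emptyset$, and $\Omega_t\Subset U$, then $M(s)>0$ and
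\[
\sigma(\Omega_t)-\sigma(\Omega_s)\ge\int_s^t\Big(\frac V{M(\tau)}\Big)^{1/n}d\tau. \tag{5.1}
\]
\end{stmt}

We deduce it from an inequality for Bedford--Taylor capacity,
\[
\capa(K,\Omega)=\sup\Big\{\int_K(dd^cw)^n:\ w\text{ is plurisubharmonic on }\Omega,\
-1\le w\le0\Big\}.
\]
When $n=1$ this inequality goes back to Gr\"otzsch.

\begin{stmt}{Lemma 5.2}
Suppose $K\subset\Omega\subset F\subset Y$, where $\Omega$ is open, $K,F$ are compact, and $K$
is not pluripolar. Then
\[
\capa(K,\Omega)\,\big(\sigma(F)-\sigma(K)\big)^n\ge V.
\]
\end{stmt}

\begin{proof}
We lower an obstacle over $K$ and, as in \cite{BBo}, follow the energy of its envelope. Write
$c=\capa(K,\Omega)$. For $\lambda\ge0$ let $h_\lambda=-\lambda$ on $K$ and $h_\lambda=0$ on
$F\setminus K$, and let $\psi_\lambda=\varphi_{F,h_\lambda}$. Then
\[
\psi_0=\varphi_F,\qquad\psi_\lambda\le\varphi_K-\lambda. \tag{5.2}
\]
On $\Omega$ we have $-\lambda\le g+\psi_\lambda\le0$, and so
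$\int_K\omega_{\psi_\lambda}^n\le c\lambda^n$.

Let $\lambda<\mu$. By (2.3), almost everywhere with respect to $\omega_{\psi_\mu}^n$ we have
$g+\psi_\mu=h_\mu$ and $g+\psi_\lambda\le h_\lambda$. Therefore (2.1) gives
\[
E(\psi_\mu)-E(\psi_\lambda)\ge\frac1V\int_F(h_\mu-h_\lambda)\,\omega_{\psi_\mu}^n
\ge-\frac cV\,\mu^n(\mu-\lambda).
\]
Summing over finer and finer partitions of an interval $[0,\lambda]$ we obtain
\[
E(\psi_\lambda)-E(\psi_0)\ge-\frac{c\lambda^{n+1}}{(n+1)V}.
\]
Together with (5.2) and (2.4) this yields
\[
n\big(\sigma(F)-\sigma(K)\big)\ge(n+1)\lambda-\frac{c\lambda^{n+1}}V
\qquad\text{for all }\lambda\ge0.
\]
In particular $c>0$. With $\lambda=(V/c)^{1/n}$ the right hand side is $n(V/c)^{1/n}$, and the
lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem 5.1]
It suffices to prove, under the assumptions of the theorem, that
\[
M(t)\,\big(\sigma(\Omega_t)-\sigma(\Omega_s)\big)^n\ge V(t-s)^n. \tag{5.3}
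\]
Indeed, there is an $s'<s$ with $\Omega_{s'}\ne\emptyset$, and (5.3) for the pair $s',s$ shows
$M(s)>0$. Further, (5.3) applied to the intervals of a partition of $[s,t]$ bounds the left hand
side of (5.1) from below by Riemann sums of the monotone function $(V/M)^{1/n}$.

Choose an open $U'$ with $\Omega_t\Subset U'\Subset U$, and smooth plurisubharmonic $u_j$ on
$U'$ that decrease to $u$. (As $Y$ is Stein, these can be obtained by embedding, holomorphic
retraction, and convolution.) Fix $\tau\in(s,t)$ and a nonpluripolar compact
$K\subset\Omega_s$. Let
\[
O_j=\{u_j<\tau\},\qquad F_j=\{u_j\le\tau\},\qquad M_j=\int_{O_j}(dd^cu_j)^n.
\]
Then $F_j$ is a compact subset of $\Omega_t$. For large $j$ we have $u_j<s$ on $K$. If $w$ is
plurisubharmonic on $O_j$ and $-1\le w\le0$, then $u_j-\tau<(\tau-s)w$ on $K$, while
$u_j-\tau=0$ on $\partial O_j$. The comparison principle gives
$(\tau-s)^n\int_K(dd^cw)^n\le M_j$. Hence $\capa(K,O_j)\le M_j/(\tau-s)^n$, and by Lemma 5.2
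\[
M_j\,\big(\sigma(\Omega_t)-\sigma(K)\big)^n\ge M_j\,\big(\sigma(F_j)-\sigma(K)\big)^n
\ge V(\tau-s)^n. \tag{5.4}
\]

Consider $\chi(y)=\big(\max(y,t)-\max(y,\tau)\big)/(t-\tau)$, which decreases from $1$ on
$(-\infty,\tau]$ to $0$ on $[t,\infty)$. By the convergence theorem of Bedford--Taylor,
$\chi(u_j)(dd^cu_j)^n\to\chi(u)(dd^cu)^n$ weakly. All these measures are carried by
$\Omega_t\Subset U'$, and so
\[
\limsup_{j\to\infty}M_j\le\int\chi(u)(dd^cu)^n\le M(t).
\]
In (5.4) let $j\to\infty$, then let $\tau\to t$ and $\sigma(K)\to\sigma(\Omega_s)$. This proves
(5.3).
\end{proof}

\section{Symmetrization}

Theorems 3.1 and 5.1 combine as follows. Let $\Omega\Subset Y$ be a domain and
$u\in\cP_0(\Omega)$. For $t<0$ the set $\{u<t\}$ is relatively compact in $\Omega$. Therefore,
with $M$ as in Theorem 5.1,
\[
\nu(u<t)\le C_D\exp a\Big(\sigma(\Omega)-\int_t^0\big(V/M(\tau)\big)^{1/n}d\tau\Big),
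\qquad\inf u<t\le0. \tag{6.1}
\]
From now on we stay in the standard case. We will see that the right hand side of (6.1) is then
the distribution function of a radial function.

Let $B=B_{r(\Omega)}$. Radial elements of $\cP_0(B)$ are of the form $q(\log|z|^2)$, where $q$
is a bounded, continuous, convex, increasing function on $(-\infty,\sigma(\Omega)]$ that
vanishes at $\sigma(\Omega)$. If $q'$ denotes the left derivative, then
\[
\int_{\log|z|^2<x}\big(dd^cq(\log|z|^2)\big)^n=q'(x)^n. \tag{6.2}
\]

\begin{stmt}{Theorem 6.1}
Let $u\in\cP_0(\Omega)$ and $M(t)=\int_{u<t}(dd^cu)^n$. There is a unique radial
$u^\#\in\cP_0(B)$ such that $\int_{u^\#<t}(dd^cu^\#)^n=M(t)$ for all $t$. It satisfies
$\inf u^\#=\inf u$ and
\[
|\{u<t\}|\le|\{u^\#<t\}|,\qquad t\in\bR. \tag{6.3}
\]
\end{stmt}

\begin{proof}
For $t>0$ inequality (6.3) says $|\Omega|\le|B|$, which we know from section 3. If $u\equiv0$
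there is nothing more to prove. Otherwise $u<0$ on $\Omega$. Let $t_0=\inf u$. On $(t_0,0)$ the
function $M$ is finite, increasing, left continuous, and by Theorem 5.1 positive. Hence
\[
\theta(t)=\sigma(\Omega)-\int_t^0M(\tau)^{-1/n}\,d\tau,\qquad t_0<t\le0, \tag{6.4}
\]
is continuous, concave, and strictly increasing, with left derivative $M^{-1/n}$. Let $q$ be its
inverse. If $\theta$ has a finite limit at $t_0$, extend $q$ by the constant $t_0$ to the left.
Then $u^\#=q(\log|z|^2)$ is in $\cP_0(B)$, and $\inf u^\#=t_0$. For $t_0<t\le0$
\[
\{u^\#<t\}=\{\log|z|^2<\theta(t)\},\qquad q'\big(\theta(t)\big)^n=M(t). \tag{6.5}
\]
By (6.2) $u^\#$ has the required distribution. Conversely, if $q(\log|z|^2)\in\cP_0(B)$ has this
distribution, then (6.2) forces $\inf q=t_0$, and forces the inverse of $q$ on $(t_0,0]$ to be
(6.4). This proves uniqueness.

By (6.5) $|\{u^\#<t\}|=|B_1|e^{n\theta(t)}$. So for $t_0<t\le0$ inequality (6.3) is the same as
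(6.1). For $t\le t_0$ both sets in (6.3) are empty.
\end{proof}

Given a nonnegative $f\in L^1(\Omega)$, let
\[
F(y)=\sup\Big\{\int_Sf:\ S\subset\Omega,\ |S|\le y\Big\},\qquad
v(z)=-\frac1n\int_{|B_{|z|}|}^{|B|}F(y)^{1/n}\,\frac{dy}y.
\]
As a function of $x=\log|z|^2$, $v$ has derivative $F(|B_1|e^{nx})^{1/n}$. Thus $v$ is
plurisubharmonic on $B$, and $(dd^cv)^n$ gives $B_r$ the mass $F(|B_r|)$. Its density is
therefore the radially decreasing rearrangement of $f$, extended by $0$. This is the function
$v$ of Theorem 1.3.

\begin{stmt}{Theorem 6.2}
If $u\in\cP_0(\Omega)$ and $(dd^cu)^n$ has a density $\le f$, then $u^\#\ge v$. Consequently
$|\{u<t\}|\le|\{v<t\}|$ for all $t$, and
\[
\sup_\Omega|u|\le\frac1n\int_0^{|B|}F(y)^{1/n}\,\frac{dy}y. \tag{6.6}
\]
\end{stmt}

\begin{proof}
We keep the notation of the previous proof. If $x=\theta(t)$, then by (6.5) and (6.3)
\[
q'(x)^n=M(t)\le F\big(|\{u<t\}|\big)\le F\big(|B_1|e^{nx}\big).
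\]
If $x$ is to the left of the range of $\theta$, then $q'(x)=0$. So the derivative of $u^\#$ with
respect to $x$ is nowhere greater than the derivative of $v$. As both functions vanish on
$\partial B$, we have $u^\#\ge v$. The rest follows from Theorem 6.1.
\end{proof}

When $v$ is bounded, (6.6) is an equality for $\Omega=B$ and $u=v$. If $f\in L^p$, $p>1$, then
$F(y)\le\|f\|_p\,y^{1-1/p}$, and (6.6) gives Ko\l odziej's estimate in the explicit form
\[
\sup_\Omega|u|\le\frac p{p-1}\big(|B|^{1-1/p}\,\|f\|_p\big)^{1/n}.
\]

\section{Sharp inequalities}

As before, $\Omega\subset\bC^n$ is a bounded domain and $B=B_{r(\Omega)}$. For
$u\in\cP_0(\Omega)$ let
\[
m(u)=\int_\Omega(dd^cu)^n,\qquad e(u)=\int_\Omega(-u)(dd^cu)^n.
\]
Theorem 6.1 implies that for any increasing $\Phi:[0,\infty)\to[0,\infty)$
\[
m(u^\#)=m(u),\qquad e(u^\#)=e(u),\qquad\int_\Omega\Phi(-u)\le\int_B\Phi(-u^\#). \tag{7.1}
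\]
So every upper bound for $\int\Phi(-u)$ in terms of $m(u)$ or $e(u)$ that is valid for radial
functions on $B$ is valid on $\cP_0(\Omega)$. In particular, for each $p>0$, among domains of
given transfinite diameter the ball has the largest Sobolev constant
$\sup_u\|u\|_p/e(u)^{1/(n+1)}$. For $p=n+1$ this is a Faber--Krahn theorem. Here are further
instances.

\begin{stmt}{Theorem 7.1}
Let $u\in\cP_0(\Omega)$.

(a) If $m(u)<n^n$, then $\displaystyle\int_\Omega e^{-u}\le\frac{|B|}{1-m(u)^{1/n}/n}$.

(b) If $\Omega$ is hyperconvex and $K\subset\Omega$ is compact and not pluripolar, then
\[
|K|\le|B|\exp\big(-n\capa(K,\Omega)^{-1/n}\big).
\]

(c) If $e(u)\le1$, then $\displaystyle\int_\Omega\exp\big(n|u|^{(n+1)/n}\big)\le c_n|B|$, where
$c_n$ depends only on $n$.

(d) $\displaystyle\log\frac1{|B|}\int_\Omega e^{-u}\le\frac{e(u)}{(n+1)^{n+1}}
+\sum_{k=1}^n\frac1k$.

\noindent When $\Omega$ is a ball, the bounds in (a) and (b), the factor $n$ in the exponent in
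(c), and both constants in (d) are best possible.
\end{stmt}

\begin{proof}
After a dilation $B=B_1$. Write $u^\#=q(\log|z|^2)$. By (6.2) and (7.1)
\[
q'\le m(u)^{1/n},\qquad e(u)=\int_{-\infty}^0M(t)\,dt=\int_{-\infty}^0q'(x)^{n+1}dx.
\]

(a) The bound on $q'$ gives $u^\#\ge m(u)^{1/n}\log|z|^2$. The claim follows from (7.1), since
$\int_B|z|^{-2c}=|B|\,n/(n-c)$ for $c<n$.

(b) Take for $u$ the regularized relative extremal function of $K$. It is in $\cP_0(\Omega)$,
equals $-1$ almost everywhere on $K$, and $m(u)=\capa(K,\Omega)$. For $-1<t<0$, by (6.3) and the
lower bound for $u^\#$ in (a),
\[
|K|\le|\{u^\#<t\}|\le|B|\exp\big(nt\,m(u)^{-1/n}\big).
\]
Let $t\to-1$.

(c) The increasing function $w(s)=-n^{n/(n+1)}q(-s/n)$, $s\ge0$, satisfies $w(0)=0$ and
$\int_0^\infty(w')^{n+1}=e(u)\le1$. By (7.1) the integral in (c) is at most
\[
|B|\int_0^\infty\exp\big(w(s)^{(n+1)/n}-s\big)\,ds.
\]
That for such $w$ the last integral has a bound depending only on $n$ is Moser's one
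dimensional inequality \cite{Mo}.

(d) The one variable inequality needed here is classical, cf.\ \cite{CC}; we include a proof.
Put $y=q/(n+1)$ and
\[
I=\frac1{|B|}\int_Be^{-u^\#}=\int_{-\infty}^0ne^{nx-(n+1)y(x)}dx.
\]
Define an increasing bijection $p:(-\infty,0]\to(0,1]$ by
$p^{n-1}p'=e^{nx-(n+1)y}/I$, $p(-\infty)=0$. We integrate the identity
$\log I=nx-(n+1)y-\log(p^{n-1}p')$ against the probability measure $d(p^n)$. Integration by
parts and the inequality $(n+1)y'p^n\le(y')^{n+1}+np^{n+1}$ give
\[
\log I\le\int(y')^{n+1}dx-n\int p^n(1-p)\,dx-\int\log(p^{n-1}p')\,d(p^n).
\]
The first term is $e(u)/(n+1)^{n+1}$. With $\kappa=p(1-p)/p'$, the other two add up to
\[
\int(\log\kappa-\kappa)\,d(p^n)-\int_0^1\log\big(p^n(1-p)\big)\,d(p^n)
\le-1+\Big(1+\sum_{k=1}^n\frac1k\Big).
\]
By (7.1) this proves (d).

As to optimality, concentric balls give equality in (b). For (a) and (c) use the functions
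$c\max(\log|z|^2,-R)$ with $R\to\infty$, where $c$ is fixed in (a) and $c^{n+1}R=1$ in (c). For
(d) use $u=(n+1)\log\big((\var+|z|^2)/(\var+1)\big)$. Here the left hand side of (d) is
$\log(1+1/\var)$, while
\[
\frac{e(u)}{(n+1)^{n+1}}=\log(1+1/\var)-\sum_{k=1}^n\frac1{k(1+\var)^k}.
\]
Let $\var\to0$.
\end{proof}

\section{Symmetrization and action}

In this section we identify $\varphi\in\cP(\bP_n)$ with the entire plurisubharmonic function
$u=g+\varphi=\log^+|z|^2+O(1)$, and write $E(u),E_D(u)$ accordingly. The Schwarz symmetrization
$u^\circ$ of $u$ is the radial function for which each $\{u^\circ<t\}$ is an open ball about
$0$, of the same volume as $\{u<t\}$. We denote by $u^\flat$ its largest plurisubharmonic
minorant, again a radial bounded potential. The map $u\mapsto u^\flat$ is increasing and fixes
radial potentials.

Recall from \cite{L1} that an invariant convex Lagrangian assigns a number $L(\xi)$ to each
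bounded Borel function $\xi$, viewed as a tangent vector at a potential $u$. It is convex in
$\xi$, and depends only on the distribution of $\xi$ with respect to $(dd^cu)^n$. Hence $L$ can
also be evaluated on bounded Borel functions on $(0,1)$. Strong continuity means continuity
under bounded, almost everywhere convergence. The least action $\cL_T(v,u)$ is the infimum of
$\int_0^TL(\dot w(t))\,dt$ over paths $w$ of bounded potentials from $v$ to $u$ that are
piecewise $C^1$ in the supremum norm. We call $L$ decreasing if $\xi\le\eta$ implies
$L(\xi)\ge L(\eta)$.

\begin{stmt}{Theorem 8.1}
Let $L$ be a strongly continuous, invariant, convex, decreasing Lagrangian, and $T>0$. If $u,v$
are bounded potentials on $\bP_n$ and $v$ is radial, then $\cL_T(v,u^\flat)\le\cL_T(v,u)$.
\end{stmt}

The key is the Lagrangian $L(\xi)=-\int\xi\,(dd^cu)^n$, whose action is the decrease of energy.

\begin{stmt}{Lemma 8.2}
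Every bounded potential $u$ on $\bP_n$ satisfies $E(u^\flat)\ge E(u)$.
\end{stmt}

\begin{proof}
Let $\Omega_t$ and $M(t)\le1$ be as in Theorem 5.1. If $K\subset\Omega_s$ is compact and not
pluripolar, then $u-s\le g+\varphi_K$. Hence $\sigma(\Omega_s)\le s-E_D(u)$. Apply (5.1) on
$[t,s]$ and let $s\to\infty$. For $t>\inf u$ we obtain
\[
-\infty<\sigma(\Omega_t)\le\theta(t),\qquad\text{where}\quad
\theta(t)=t-E_D(u)-\int_t^\infty\big(M(\tau)^{-1/n}-1\big)\,d\tau. \tag{8.1}
\]
In particular the integral converges. As in the proof of Theorem 6.1, the inverse $q$ of
$\theta$ defines a radial plurisubharmonic $w=q(\log|z|^2)$, such that $w$ and $u$ have the same
distribution with respect to their Monge--Amp\`ere measures. Since $q(x)-x\to E_D(u)$ as
$x\to\infty$, $w$ is a bounded potential and $E_D(w)=E_D(u)$. By (2.2) therefore $E(w)=E(u)$.

Theorem 3.1 and (8.1) give $|\Omega_t|\le|B_1|e^{n\theta(t)}=|\{w<t\}|$. This means
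$w\le u^\circ$, so $w\le u^\flat$, and $E(u)=E(w)\le E(u^\flat)$.
\end{proof}

\begin{proof}[Proof of Theorem 8.1]
Write $u\wedge v$ for the largest plurisubharmonic minorant of $\min(u,v)$. We use the rise
$\rho=\rho[v,u]$ of \cite{L2}. It is a bounded decreasing function on $(0,1)$ such that
\[
\cL_T(v,u)=TL(\rho/T),\qquad E\big(u\wedge(v+\tau)\big)-E(v)=\int_0^1\min(\rho,\tau),
\quad\tau\in\bR. \tag{8.2}
\]
For $u,v\in\cH$ these formulas are contained in \cite[Lemmas 3.2, 3.4, 4.1]{L2}. They pass to
bounded decreasing limits by \cite[Theorem 1.2]{L2} and \cite[Lemmas 9.3, 9.4]{L1}.

Since $v+\tau$ is radial, $\big(u\wedge(v+\tau)\big)^\flat\le u^\flat\wedge(v+\tau)$. By Lemma
8.2, then, $E\big(u\wedge(v+\tau)\big)\le E\big(u^\flat\wedge(v+\tau)\big)$. With
$\rho^\flat=\rho[v,u^\flat]$ this reads
\[
\int_0^1\min(\rho,\tau)\le\int_0^1\min(\rho^\flat,\tau)\qquad\text{for all }\tau\in\bR.
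\tag{8.3}
\]
In particular $\int\rho\le\int\rho^\flat$, and we can choose $c$ so that
$\tilde\rho=\min(\rho^\flat,c)$ has the same integral as $\rho$. Inequality (8.3) remains true
with $\tilde\rho$ in place of $\rho^\flat$. Thus $\tilde\rho$ is majorized by $\rho$ in the
sense of Hardy--Littlewood--P\'olya.

Divide $(0,1)$ into $N$ equal intervals, and let $\tilde\rho_N,\rho_N$ be the step functions
obtained by averaging $\tilde\rho,\rho$ over them. Majorization implies that $\tilde\rho_N$ is a
convex combination of rearrangements of $\rho_N$, whence $L(\tilde\rho_N/T)\le L(\rho_N/T)$. By
strong continuity we can let $N\to\infty$. As $L$ is decreasing,
\[
L(\rho^\flat/T)\le L(\tilde\rho/T)\le L(\rho/T),
\]
and (8.2) completes the proof.
\end{proof}

Action enters in a second way, too. The level sets of a circle invariant function trace a path
of potentials on $D=\bP_{n-1}$, and the energy of the function is an action along this path. We
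use this to justify the choice of $B$ in Theorem 6.1.

\begin{stmt}{Example 8.3}
Let $n\ge2$, let $\psi$ be a K\"ahler potential on $\bP_{n-1}$, and
$\Omega=\{z:\log|z|^2+\psi([z])<0\}$. If in Theorem 6.1 we replace $B$ by $B_r$ with
$r<r(\Omega)$, then (6.3) fails for some $u\in\cP_0(\Omega)$.
\end{stmt}

The maximum principle on lines through $0$ shows that for $K=\{\log|z|^2+\psi\le t\}$ we have
$g+\varphi_K=\max(\log|z|^2+\psi-t,0)$. Hence $\sigma(\Omega)=-E_D(\psi)$. Choose $c$ so large
that $\gamma_\tau=\tau\psi+c\tau(\tau-1)$ is a subgeodesic on a neighborhood of $[0,1]$. For
large $R$ let
\[
\psi_t=\gamma_{1+t/R}-t,\qquad\text{so that}\quad\dot\psi_t=-1+\dot\gamma_{1+t/R}/R<0,
\qquad-R\le t\le0.
\]
Define $u=t$ on the hypersurface $\log|z|^2+\psi_t=0$, and $u=-R$ on the ball $\log|z|^2\le-R$.
The hypersurface $\operatorname{Re}s=u(z)$ has the plurisubharmonic defining function
$\log|z|^2+\psi_{\operatorname{Re}s}$, which implies $dd^cu\ge0$ where $u>-R$. Since $u$ is
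continuous and $\ge-R$, it is in $\cP_0(\Omega)$.

Along $\{u=t\}$ we have $d^cu=|\dot\psi_t|^{-1}d^c(\log|z|^2+\psi_t)$. By Stokes' theorem and
integration over the circle fibers,
\[
M(t)=\int_{u=t}d^cu\wedge(dd^cu)^{n-1}=\int_D|\dot\psi_t|^{-n}\,\omega_{\psi_t}^{n-1},
\qquad-R<t<0.
\]
So $e(u)=\int M(t)\,dt$ is the action of the path $\psi_t$ for the Lagrangian
$\int_D|\xi|^{-n}\omega_\psi^{n-1}$, which is invariant, and convex on negative vectors $\xi$.
Expanding in $1/R$,
\[
\int_{-R}^0M(t)^{-1/n}dt=R-\int_0^1\!\int_D\dot\gamma_\tau\,\omega_{\gamma_\tau}^{n-1}\,d\tau
+O(1/R)=R+\sigma(\Omega)+O(1/R).
\]
If we symmetrize in $B_r$, then $\log r^2$ replaces $\sigma(\Omega)$ in (6.4), and
\[
\lim_{t\to-R}\theta(t)=-R+\log\big(r/r(\Omega)\big)^2+O(1/R)<-R
\]
for large $R$. But for every $t>-R$ the set $\{u<t\}$ contains the ball $\log|z|^2\le-R$.
Therefore (6.3) fails when $t$ is close to $-R$.

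\end{document}
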